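\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\CF{\operatorname{CF}}
\def\HF{\operatorname{HF}}
\def\CFK{\operatorname{CFK}}
\def\PD{\operatorname{PD}}
\def\s{\mathfrak{s}}
\def\t{\mathfrak{t}}
\def\e{\mathbf{e}}
\def\x{\mathbf{x}}
\def\y{\mathbf{y}}
\def\conn{\mathbin{\#}}
\def\CPbar{\overline{\mathbb{CP}}{}^2}

\begin{document}

\title{Heegaard Floer correction terms in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Heegaard Floer $d$ invariant depends on the field of coefficients, and we determine all the ways in which it can do so for integer homology spheres. For every prime $p$, there is a homology sphere whose $d$ invariant is $2$ in characteristic $p$ and $0$ in every other characteristic. It follows that the $d$ invariants split off a summand of infinite rank from the homology cobordism group, and from its quotient by the Seifert fibered spaces. We also obtain new restrictions on the cross-sections of $4$-manifolds with the homology of $S^1 \times S^3$.
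\end{abstract}
\maketitle

\section{Introduction}

The correction term $d(Y,\s)$ of Ozsv\'ath and Szab\'o \cite{OSAbs}, which is modeled on an invariant of Fr{\o}yshov, is one of the main tools for studying the $4$-manifolds bounded by a rational homology sphere $Y$. It also says something about closed $4$-manifolds. If $X$ has the homology of $S^1\times S^3$, a \emph{cross-section} of $X$ is a connected, oriented hypersurface generating $H_3(X)$. Fr{\o}yshov \cite{Fr} observed that the correction term of a rational homology sphere cross-section is an invariant of $X$, and Levine and Ruberman \cite{LR} extended this to arbitrary cross-sections.

Each of these constructions starts from a choice of coefficient field. Levine and Ruberman, like most authors, use the field of two elements, whereas Fr{\o}yshov defines a monopole invariant in each characteristic. Whether the choice matters is a basic question about the theory. Integral Heegaard Floer homology can have torsion \cite{JM}, and Rasmussen's invariant from Khovanov homology is known to depend on the field \cite{LZ}. To our knowledge, however, no $3$-manifold has been shown to have different correction terms over two fields.

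In this paper, we show that the correction terms in different characteristics are independent. Write $d_p$ for the invariant over a field of characteristic $p$, where $p$ is zero or a prime.

\begin{theorem}\label{thm:main}
For every prime $p$, there is an integer homology $3$-sphere $\Sigma_p$ such that $d_p(\Sigma_p)=2$ and $d_q(\Sigma_p)=0$ for all $q\ne p$, including $q=0$.
\end{theorem}

This determines every relation among the $d_p$ on the homology cobordism group $\Theta^3_\Z$. Let $\Theta_{SF}\subset\Theta^3_\Z$ be the subgroup generated by Seifert fibered homology spheres.

\begin{corollary}\label{cor:theta}
A sequence $(a_0,a_2,a_3,a_5,\dots)$ of even integers is the sequence of correction terms of an integer homology sphere if and only if $a_p=a_0$ for all but finitely many $p$. Moreover, the maps $\frac12(d_p-d_0)$ define a split surjection
\[
\Theta^3_\Z/\Theta_{SF}\longrightarrow\bigoplus_{p\text{ prime}}\Z .
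\]
\end{corollary}

Dai, Hom, Stoffregen, and Truong \cite{DHST} first found a summand of infinite rank in $\Theta^3_\Z$, and Hendricks, Hom, Stoffregen, and Zemke \cite{HHSZ} showed that $\Theta^3_\Z/\Theta_{SF}$ is infinitely generated. Both arguments use involutive Floer homology. The homomorphisms in Corollary \ref{cor:theta} come from the ordinary theory, and they are invariant under arbitrary rational homology cobordisms. In Section \ref{sec:app}, we also use them to obstruct certain cross-sections, and metrics of positive scalar curvature, in cases where all the invariants of \cite{LR} vanish.

The proof of Theorem \ref{thm:main} has three steps. In Section \ref{sec:stair}, we find two products of staircase complexes between which a certain filtered chain map exists exactly when $p$ is invertible. The map has to send a square to a polygon that wraps $p$ times around it, and it can do so only by averaging over the $p$ sheets. (A related dependence of min-max values on the field is known in Morse theory; see Laudenbach's example in \cite{Wei}.) In Section \ref{sec:seifert}, we show that every staircase is the knot Floer complex, in one spin$^c$ structure, of a fiber in a Seifert fibered space. Together these steps produce a rational homology sphere whose correction term depends on the field. In Section \ref{sec:integral}, we show that any correction term of any rational homology sphere is realized, up to a constant independent of the field, by an integer homology sphere.

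\section{The surgery formulas}\label{sec:prelim}

In this section, we state the results from Heegaard Floer theory that we use. The theorems of Ozsv\'ath and Szab\'o quoted here are stated over $\Z$ in the original papers, and we use them with coefficients in an arbitrary field $\F$.

\subsection{Heegaard Floer preliminaries}

Let $C$ be a finitely generated, free, graded complex over $\F[U]$, where $U$ has degree $-2$, and suppose that $H_*(C)$ has rank one. Let $d(C)$ be the largest degree of a homogeneous element of $H_*(C)$ that is not $U$-torsion. We call $H_*(C)$ a \emph{tower} if it is isomorphic to $\F[U]$. For a rational homology sphere $Y$, set $d_\F(Y,\s)=d(\CF^-(Y,\s;\F))$, with the grading normalized so that $d_\F(S^3)=0$.

By \cite[Sections 4 and 9]{OSAbs}, $d_\F$ is additive under connected sum, changes sign under orientation reversal, is invariant under conjugation of $\s$, and is an even integer for integer homology spheres. If $W$ is a negative definite cobordism from $Y$ to $Y'$ and $\t$ is a spin$^c$ structure on $W$, then
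\begin{equation}\label{eq:ineq}
d_\F(Y',\t|_{Y'})\ \ge\ d_\F(Y,\t|_Y)+\frac{c_1(\t)^2+b_2(W)}{4}.
\end{equation}

\begin{lemma}\label{lem:finite}
For fixed $(Y,\s)$, the number $d_\F(Y,\s)$ is bounded independently of $\F$ and depends only on the characteristic of $\F$. It equals $d_0(Y,\s)$ in all but finitely many characteristics.
\end{lemma}

\begin{proof}
The top degree of $\CF^-(Y,\s;\Z)$ is an upper bound, and the same bound for $-Y$ gives a lower bound. Thus $d_\F$ is determined by the rank of $\HF^-\to\HF^\infty$ in finitely many degrees. These ranks are computed from finitely many integer matrices.
\end{proof}

\subsection{Knots in rational homology spheres}

Let $K$ be an oriented knot in a rational homology sphere $Y$. For each spin$^c$ structure $\s$, the complex $C=\CFK^\infty(Y,K,\s)$ is free over $\F[U,U^{-1}]$ and has two filtrations, $i$ and $j$. The first takes values in $\Z$ and the second in a coset of $\Z$ in $\Q$. We have $C\{i\le0\}=\CF^-(Y,\s)$, and we set
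\[
A_s=C\{i\le 0,\ j\le s\}.
\]
Up to filtered homotopy equivalence, connected sum of knots corresponds to tensor product \cite[Theorem 5.1]{OSRat}. Reversing the orientation of the Heegaard surface gives a knot in $-Y$, the \emph{mirror}, whose complex is the dual $C^\vee$.

If $W$ is the trace of surgery on $K$, let $\hat S\in H_2(W;\Q)$ be the class of a capped-off rational Seifert surface, scaled to meet the cocore once. Then $\hat S^2$ is the rational self-linking number of the framed knot. For a spin$^c$ structure $\t$ on a negative definite cobordism consisting of one $2$-handle, write
\[
\delta(\t)=\tfrac14(c_1(\t)^2+1).
\]

\begin{theorem}[{\cite[Theorem 4.1]{OSRat}}]\label{thm:large}
Fix $\s$ and $s$. Let $Y_N$ be the result of surgery on $K$ with a sufficiently large positive framing, and let $V$ be the trace with reversed orientation, viewed as a cobordism from $Y_N$ to $Y$. Let $\t$ be the extension of $\s$ to $V$ with
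\[
\langle c_1(\t),\hat S\rangle-\hat S^2=2s,
\]
the square being taken in $V$. Then there is an isomorphism $\HF^-(Y_N,\t|_{Y_N})\cong H_*(A_s)$ that raises degree by $\delta(\t)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 6.1]{OSRat}}]\label{thm:cone}
Let $W$, from $Y$ to $Y'$, be the trace of a surgery on $K$ with $\hat S^2<0$. For a spin$^c$ structure $\t$ on $W$, let $B_\t$ be $\CF^-(Y,\t|_Y)$ with degrees raised by $\delta(\t)$. Let $A_\t$ be the subcomplex $A_s\subset \CFK^\infty(Y,K,\t|_Y)$, where
\[
2s=\langle c_1(\t),\hat S\rangle+\hat S^2,
\]
with degrees raised by $\delta(\t)+1$. Then $\HF^-(Y',\s')$ is the homology of the mapping cone of a map $\bigoplus A_\t\to\bigoplus B_\t$. Both sums are taken over finite sets of spin$^c$ structures $\t$ that restrict to $\s'$.
\end{theorem}

In \cite{OSRat}, these results are phrased in terms of $\HF^+$, which determines $\HF^-$ as a graded module. The formulas for the Chern classes and the absolute gradings are worked out in \cite{Ra,HL}. They are Maslov index computations and do not involve the coefficients.

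\subsection{Plumbings}

Let $X$ be a negative definite plumbing of spheres along a weighted tree. Identify spin$^c$ structures on $X$ with characteristic vectors $\kappa\in H_2(X;\Q)$, and define a function on $H_2(X;\Z)$ by
\[
\chi_\kappa(\xi)=-\tfrac18\left((\kappa+2\xi)^2+b_2(X)\right).
\]
Regard $H_2(X;\Z)$ as a graph, in which two classes are adjacent if they differ by plus or minus a vertex of the tree. A vertex of the tree is \emph{bad} if its valence exceeds the absolute value of its weight.

\begin{theorem}[{\cite[Theorem 1.2]{OSPlumb}, \cite[Section 4]{Ne}}]\label{thm:plumb}
Suppose the tree has at most one bad vertex. Then, for every field $\F$,
\[
d_\F(\partial X,\kappa)=-2\min\chi_\kappa .
\]
If every nonempty sublevel set of $\chi_\kappa$ is connected, then $\HF^-(\partial X,\kappa;\F)$ is a tower.
\end{theorem}

\section{Products of staircases}\label{sec:stair}

In this section, we construct the algebraic example on which the paper rests.

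\subsection{Weighted complexes}

Give $\Z^2$ the product order.

\begin{definition}
A \emph{weighted complex} is a finite cubical complex $Q$, together with a weight $w(\sigma)\in\Z^2$ for each cell $\sigma$, such that $w(\rho)\le w(\sigma)$ whenever $\rho$ is a face of $\sigma$. Weights add in products. A \emph{staircase} is an interval with vertices $0,\dots,n$ of weights $(i_x,j_x)$, where
\[
i_0>\dots>i_n\qquad\text{and}\qquad j_0<\dots<j_n,
\]
and where the edge $[x,x+1]$ has weight $(i_x,j_{x+1})$.
\end{definition}

Write $Q_{\le a}$ for the union of the cells of weight at most $a$. Let $C(Q)=C_*(Q;\F)\otimes\F[U,U^{-1}]$, where $U^k\sigma$ has degree $\dim\sigma-2k$ and filtration level $w(\sigma)-(k,k)$. For instance, $\CFK^\infty(S^3,T_{2,2k+1})$ is $C(Q)$ for the staircase with vertices of weights $(k-x,x)$, $0\le x\le k$.

Let $P$ and $Q$ be contractible weighted complexes. An \emph{$m$-map} over $\F$ is an augmentation-preserving chain map $f\colon C_*(P;\F)\to C_*(Q;\F)$ such that $f(\sigma)$ is supported in $Q_{\le w(\sigma)+(m,m)}$ for every cell $\sigma$. Let $m_\F(P,Q)$ be the least integer $m$ for which an $m$-map exists.

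\begin{lemma}\label{lem:hom}
The subcomplex $\{i\le0,\ j\le0\}$ of $C(P)^\vee\otimes C(Q)$ has $d$ invariant $-2m_\F(P,Q)$.
\end{lemma}

\begin{proof}
The subcomplex is spanned by the elements $U^k\sigma^\vee\otimes\rho$ with $w(\rho)\le w(\sigma)+(k,k)$. The differential lowers $\dim\rho-\dim\sigma$ by exactly one, so every cycle is a sum of cycles on each of which this quantity is constant. Since $P$ and $Q$ are contractible, such a cycle is non-torsion exactly when it has $\dim\rho=\dim\sigma$ and acts nontrivially on $H_0$. Hence there is a non-torsion class in degree $-2m$ if and only if there is one of the form $U^mf$, where $f$ is an $m$-map.
\end{proof}

\subsection{The basic example}

\begin{proposition}\label{prop:example}
For every prime $p$, there are products of staircases $P$ and $Q$ such that $m_\F(P,Q)=1$ if $\F$ has characteristic $p$, and $m_\F(P,Q)=0$ otherwise.
\end{proposition}

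\begin{proof}
The complex $Q$ is the cube $[0,6]^{2p}$, divided into unit cubes. Denote the coordinate directions by $\e_1,\dots,\e_p$ (the \emph{first kind}) and $\e'_1,\dots,\e'_p$ (the \emph{second kind}). Give each direction two labels in $\{1,\dots,p\}$:
\[
k(\e_r)=l(\e_r)=k(\e_r')=r,\qquad l(\e'_r)\equiv r+1\pmod p.
\]
Set $g=p+2$ and $H=4p+3$. For a direction with labels $k$ and $l$, define functions $\alpha$ and $\beta$ of the corresponding coordinate $x$ by the following table.
\[
\begin{array}{c|ccccc}
x&0,1&2&3&4,5,6\ \text{(first kind)}&4,5,6\ \text{(second kind)}\\ \hline
\alpha(x)&0&k&-1-k&-1&-H\\
\beta(x)&0&l&-1-l&-H&-1
\end{array}
\]
Fix an integer $D$ that is very large compared to $p$. Make this factor of the cube into a staircase by giving the vertex $x$ the weight $(\alpha(x)-Dx,\ \beta(x)+Dx)$.

For a vertex $\x$ of $Q$, let $\alpha(\x)$ and $\beta(\x)$ be the sums over all coordinates, and call the sum $|\x|$ of the coordinates its \emph{level}. A cell with lowest vertex $\x$ and highest vertex $\y$ has weight
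\[
(\alpha(\x)-D|\x|,\ \beta(\y)+D|\y|).
\]
Every vertex of level at most $6$ has $\alpha,\beta\le3p$.

The complex $P$ is a square with vertices $b,c,c',t$, where $b$ is opposite $t$. Their weights are
\begin{align*}
w(b)&=(3p-4D,\ -H+4D), & w(c)&=(-1-5D,\ -g+5D),\\
w(t)&=(-H-6D,\ 3p+6D), & w(c')&=(-g-5D,\ -1+5D).
\end{align*}
Since $w(b)+w(t)=w(c)+w(c')$, these weights extend to make $P$ a product of two staircases, each with one edge.

Because $D$ is large, the subcomplex $Q_{\le w(\sigma)}$ for each cell $\sigma$ of $P$ consists of all cells whose vertices lie in the following set.
\[
\begin{array}{c|l}
\sigma&\text{vertices of }Q_{\le w(\sigma)}\\ \hline
b&\text{level 4 with }\beta\le-H\\
c&\text{level 5 with }\alpha\le-1\text{ and }\beta\le-g\\
c'&\text{level 5 with }\alpha\le-g\text{ and }\beta\le-1\\
t&\text{level 6 with }\alpha\le-H\\
bc\ \ (\text{resp. }bc')&\text{all of level 4, and level 5 with }\beta\le-g\ \ (\text{resp. }\beta\le-1)\\
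ct\ \ (\text{resp. }c't)&\text{all of level 6, and level 5 with }\alpha\le-1\ \ (\text{resp. }\alpha\le-g)\\
P&\text{all of levels 4, 5, and 6}
\end{array}
\]
Let $\Gamma_\beta=Q_{\le w(bc')}$ and $\Gamma_\alpha=Q_{\le w(ct)}$. These are graphs, and they contain $Q_{\le w(bc)}$ and $Q_{\le w(c't)}$ respectively. We need three facts.

\smallskip
(1) \emph{The complex $Q_{\le w(P)}$ has $H_1=0$.} Let $Q^n$ be the subcomplex spanned by the vertices of levels $n$ through $6$. Then $Q^0$ contracts to the origin. For $n\le3$, the cells with a given lowest vertex of level $n$ form a shifted copy of the augmented chain complex of the $(5-n)$-skeleton of a simplex. So $H_*(Q^n,Q^{n+1})$ is supported in degree $6-n\ge3$, and therefore $H_1(Q^4)\cong H_1(Q^0)=0$.

\smallskip
(2) \emph{The label $l$ is constant on the components of $\Gamma_\beta$, and $k$ is constant on those of $\Gamma_\alpha$}, in the following sense. A vertex of level $5$ with $\alpha<0$ or $\beta<0$ has a unique coordinate that is at least $3$. Call the corresponding direction its \emph{leading direction}, and give the vertex the labels of that direction.

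Two vertices of level $5$ with a common neighbor differ by moving one unit from one coordinate to another. If their leading directions $\mathbf u$ and $\mathbf v$ are different, then they are $3\mathbf u+2\mathbf v$ and $2\mathbf u+3\mathbf v$. Now
\begin{equation}\label{eq:barrier}
\beta(3\mathbf u+2\mathbf v)=-1-l(\mathbf u)+l(\mathbf v),
\end{equation}
so both vertices lie in $\Gamma_\beta$ if and only if $l(\mathbf u)=l(\mathbf v)$. Thus $l$ is constant on the level $5$ vertices of each component of $\Gamma_\beta$. Conversely, if $l(\mathbf u)=l(\mathbf v)$, then $5\mathbf u$ and $5\mathbf v$ are joined in $\Gamma_\beta$ through the vertices $x\mathbf u+(5-x)\mathbf v$. The same statements hold for $k$ and $\Gamma_\alpha$.

\smallskip
(3) \emph{Vertices of $Q_{\le w(c)}$ have leading direction of the first kind, and those of $Q_{\le w(c')}$ have leading direction of the second kind.} Indeed, a vertex of level $5$ whose coordinates are all at most $3$ has $\alpha,\beta\ge-1-p>-g$. Any other vertex of level $5$ has $(\alpha,\beta)=(-1,-H)$ or $(-H,-1)$, according to the kind of its leading direction.

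\smallskip
Suppose first that $p$ is invertible in $\F$. Writing $[\x]$ for a vertex viewed as a $0$-chain, define
\[
f(b)=\frac1p\sum_r[4\e_r],\quad f(c)=\frac1p\sum_r[5\e_r],\quad f(c')=\frac1p\sum_r[5\e'_r],\quad f(t)=\frac1p\sum_r[6\e'_r].
\]
These chains have the required supports. The map $f$ extends over $bc$ and $c't$ using the edges $[4\e_r,5\e_r]$ and $[5\e'_r,6\e'_r]$. By (2), the vertex $4\e_r$ is joined to $5\e'_{r-1}$ in $\Gamma_\beta$ (with indices mod $p$), and $5\e_r$ is joined to $6\e'_r$ in $\Gamma_\alpha$. So $f$ extends over $bc'$ and $ct$. By (1), it extends over the square, and we obtain a $0$-map.

Suppose next that $\F$ has characteristic $p$, and that $f$ is a $0$-map. The chains $f(c)$ and $f(c')$ are both homologous to $f(b)$ in $\Gamma_\beta$, and to $f(t)$ in $\Gamma_\alpha$. Extend $k$ and $l$ linearly to $\F$-valued functions on $0$-chains. By (2), each takes the same value on $f(c)$ as on $f(c')$. On the other hand, by (3), $l-k$ is $0$ at every vertex of $f(c)$ and is $1\in\F$ at every vertex of $f(c')$. The coefficients of $f(c')$ sum to $1$, so this is a contradiction.

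Finally, a $1$-map exists over every field. Send $b,c,c',t$ to $4\e_1,5\e_1,5\e_1',6\e_1'$. By \eqref{eq:barrier}, the path from $5\e_1$ to $5\e'_1$ described in (2) has $\beta\le0$ at its level $5$ vertices, which is now allowed. So the map extends as before. There is no $(-1)$-map over any field, because every vertex of level $4$ has $\beta\ge-H$.
\end{proof}

\section{Staircases from Seifert fibered spaces}\label{sec:seifert}

The staircases in Proposition \ref{prop:example} need not come from knots in $S^3$. In this section, we realize them in rational homology spheres. A \emph{shift} of a complex is the result of adding constants to its grading and to each of its two filtrations.

\begin{proposition}\label{prop:realize}
For every staircase $Q$, there are a Seifert fibered rational homology sphere $Y$, an oriented regular fiber $K$, and a spin$^c$ structure $\s$ with the following property. Over every field, $\CFK^\infty(Y,K,\s)$ is filtered homotopy equivalent to a shift of $C(Q)$, and the shift does not depend on the field.
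\end{proposition}

\subsection{Star-shaped plumbings}

We use trees with a central vertex $v$ and two types of legs. An \emph{ascending leg} of order $n$ is a chain of $n-1$ vertices of weight $-2$. A \emph{descending leg} of order $n$ is a single vertex of weight $-n$. The orders are at least $2$, and the weight of $v$ is minus the number of ascending legs. Only $v$ can be bad.

Let $x$ be the coefficient of $v$ in a class $\xi$. On a descending leg, call the coefficient $z$. On an ascending leg with coefficients $z_1,\dots,z_{n-1}$, use the variables $y_a=z_{a-1}-z_a$ for $1\le a\le n$, where $z_0=x$ and $z_n=0$. These satisfy $\sum y_a=x$. Then
\[
-\xi^2=\sum_{\text{asc}}\sum_ay_a^2+\sum_{\text{desc}}(nz^2-2xz),
\]
which is positive definite exactly when $\sum_{\text{asc}}1/n>\sum_{\text{desc}}1/n$. Assume that this holds.

Choose an integer $c$, and an integer $t$ for each leg. For each ascending leg, choose odd integers $\epsilon_a$ with $\sum\epsilon_a=2t-n$. The function
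\begin{equation}\label{eq:chi}
cx+\sum_{\text{asc}}\sum_a\frac{(2y_a-\epsilon_a)^2-1}{8}+\sum_{\text{desc}}\left(n\binom z2+(t-x)z\right)
\end{equation}
is integer valued and differs from $-\xi^2/2$ by an affine function. Up to a constant, it is therefore $\chi_\kappa$ for some characteristic vector $\kappa$. Let $\tau(x)$ be the minimum of $\chi_\kappa$ over classes with central coefficient $x$, and put
\[
\lambda_{n,t}(x)=\left\lfloor\frac{x-t}{n}\right\rfloor+1 .
\]
The next lemma is a special case of N\'emethi's reduction of the lattice to a single variable \cite{Ne}. We give a direct proof for this parametrization.

\begin{lemma}\label{lem:tau}
We have
\[
\tau(x+1)-\tau(x)=c+\sum_{\text{\rm asc}}\lambda_{n,t}(x)-\sum_{\text{\rm desc}}\lambda_{n,t}(x).
\]
If $\tau$ is first nonincreasing and then nondecreasing, then every nonempty sublevel set of $\chi_\kappa$ is connected.
\end{lemma}

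\begin{proof}
For fixed $x$, the legs contribute independently to \eqref{eq:chi}. We check two properties of each contribution.
\begin{enumerate}
\item[(a)] For fixed $x$, every point can be joined to every minimizer by a path along which the contribution does not increase.
\item[(b)] Some choice of coefficients on the leg is a minimizer for both $x$ and $x+1$.
\end{enumerate}

The contribution of a descending leg is convex in $z$, with successive differences $nz+t-x$. This gives (a). The value $z=\lambda_{n,t}(x)$ is a minimizer for both $x$ and $x+1$, so (b) holds, and the minimum changes by $-\lambda_{n,t}(x)$.

On an ascending leg, put $u_a=y_a-(\epsilon_a+1)/2$. The contribution is $\sum u_a(u_a+1)/2$, subject to $\sum u_a=x-t$. A step in the lattice transfers one unit between adjacent $u_a$. Such a step can interchange adjacent entries that differ by $1$ at no cost, and it can lower the contribution if adjacent entries differ by more. If all adjacent entries differ by at most $1$ but some two entries differ by more, then up to reversal the sequence contains a string $u,u+1,\dots,u+1,u+2$. Interchanges then bring $u$ next to $u+2$. So every point can be joined to one whose entries all differ by at most $1$. These points are the minimizers, and they are connected by interchanges, which proves (a).

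Raising $x$ by one raises $u_1$ by one. If we begin with a minimizer in which $u_1$ is a smallest entry, we obtain a minimizer for $x+1$. This proves (b), and the minimum changes by $u_1+1=\lambda_{n,t}(x)$.

The formula for $\tau$ follows. By (a), the part of a sublevel set with a given value of $x$ is connected or empty. By (b), the parts for $x$ and $x+1$ are joined whenever both are nonempty. Under the hypothesis on $\tau$, the values of $x$ that occur form an interval.
\end{proof}

\subsection{The complex of a regular fiber}

\begin{proof}[Proof of Proposition \ref{prop:realize}]
Draw a path in $\Z^2$ made of unit steps to the left and upward. It starts one unit to the right of the weight of the first vertex of $Q$, passes through the weights of all the vertices and edges in order, and ends one unit above the weight of the last vertex. Number its steps $0,\dots,n-1$. Set $\Delta(x)=-1$ if step $x$ is to the left and $\Delta(x)=0$ if it is upward. In particular, $\Delta(0)=-1$ and $\Delta(n-1)=0$.

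For each $t\in\{1,\dots,n-1\}$ at which $\Delta(t)-\Delta(t-1)$ is $+1$ (resp.\ $-1$), take an ascending (resp.\ descending) leg of order $n$ with parameter $t$. Take $c=-1$. There is one more ascending leg than descending leg, so the plumbing $X$ is negative definite. Let $Y=\partial X$, let $\s=\kappa|_Y$, and let $K$ be a meridian of the central vertex.

By Lemma \ref{lem:tau}, $\tau(x+1)-\tau(x)=\Delta(x)$ for $0\le x<n$. Use this equation to define $\Delta$ on all of $\Z$. Then $\Delta(x+n)=\Delta(x)+1$, so
\begin{equation}\label{eq:Delta}
\Delta(x)\le-1\ \text{ for }x<0,\qquad \Delta(x)\ge0\ \text{ for }x\ge n.
\end{equation}
Up to translation, the points $(\tau(x),\tau(x)+x)$ with $0\le x\le n$ trace out our path. We translate the weights of $Q$ accordingly; the translation may be rational.

Now let $Y_N$ be the result of surgery on $K$ with framing $N\gg0$ in the plumbing diagram. Blow up a point of the central sphere, and then repeatedly blow up a generic point of the newest exceptional sphere, $N$ times in all. In $X\conn N\CPbar$, the classes
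\[
v-E_1,\quad E_1-E_2,\quad\dots,\quad E_{N-1}-E_N,
\]
together with the old legs, span a plumbing $X_N$. It is obtained from $X$ by adding an ascending leg of order $N$, whose variables $y_a$ are the coefficients of $-E_a$. The rest of $X\conn N\CPbar$ is a single $(-1)$-framed handle. Blowing down shows that $\partial X_N=Y_N$ and that this handle is the cobordism $V$ of Theorem \ref{thm:large}.

Let $v^*\in H_2(X;\Q)$ pair to $1$ with $v$ and to $0$ with the other vertices. Then $v^*-\sum E_a$ is orthogonal to $H_2(X_N)$, and we orient $K$ so that this class is $\hat S$. Given $s\in\Z$, choose odd integers $\epsilon_a$ with $\sum\epsilon_a=2s-N$, and put $\kappa_s=\kappa+\sum\epsilon_aE_a$. Then
\[
\kappa_s\cdot\hat S-\hat S^2=2(s+s_0),\qquad\text{where }2s_0=\kappa\cdot v^*-(v^*)^2 .
\]
By Theorem \ref{thm:large}, $H_*(A_{s+s_0})\cong\HF^-(Y_N,\kappa_s)$ for large $N$.

The restriction of $\chi_{\kappa_s}$ to $H_2(X_N)$ is the sum of $\chi_\kappa$ and the term in \eqref{eq:chi} for the new leg, with parameter $t=s$. Its minimum for fixed $x$ is a function $\tau_s(x)$ with successive differences $\Delta(x)+\lambda_{N,s}(x)$. For $|x-s|\le N$, we have
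\[
\tau_s(x)=\tau(x)+\max(0,x-s).
\]
Let $x_*$ be the point of $[0,n]$ closest to $s$. By \eqref{eq:Delta}, when $N>n+|s|$, the differences of $\tau_s$ are nonpositive for $x<x_*$ and nonnegative for $x\ge x_*$. So Lemma \ref{lem:tau} and Theorem \ref{thm:plumb} show that $H_*(A_{s+s_0})$ is a tower.

Both $c_1^2$ and $b_2$ add over the decomposition $X_N\cup V$. Hence the degree of the generator of this tower is
\begin{equation}\label{eq:V}
d(A_{s+s_0})=-2\min_{0\le x\le n}\max\big(\tau(x),\ \tau(x)+x-s\big).
\end{equation}
Every point of our path dominates the weight of some vertex of $Q$, so the minimum may be taken over these weights.

Every $Q_{\le a}$ is empty or an interval, so each subcomplex $A_s$ of $C(Q)$ also has a tower as its homology. Formula \eqref{eq:V} says that the two families of towers agree after a shift that does not depend on $\F$. Apply this shift to $C=\CFK^\infty(Y,K,\s)$, and let $\theta$ generate $H_0(C)$.

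For each vertex of $Q$, choose a cycle representing $\theta$ whose filtration level is at most the weight of the vertex. The cycles at the two ends of an edge of weight $a$ are homologous in $C\{\le a\}$, because the homology of that subcomplex is a tower and so injects into $H_*(C)$. Choosing such homologies defines a filtered chain map $C(Q)\to C$, which is a quasi-isomorphism on every $A_s$. On $\bigoplus_sA_s$, it is a quasi-isomorphism of finitely generated, free, bigraded complexes over a polynomial ring in two variables. It is therefore a filtered homotopy equivalence.
\end{proof}

\begin{theorem}\label{thm:QHS}
For every prime $p$, there is a spin$^c$ rational homology sphere $(Y,\s)$ with $d_p(Y,\s)=d_0(Y,\s)-2$ and $d_q(Y,\s)=d_0(Y,\s)$ for all $q\ne p$.
\end{theorem}

\begin{proof}
Let $P$ and $Q$ be as in Proposition \ref{prop:example}. Realize each of their $2p+2$ factors by Proposition \ref{prop:realize}. Form the connected sum of the knots for $Q$ and the mirrors of the knots for $P$. In one spin$^c$ structure, the complex of this knot is a shift of $C(P)^\vee\otimes C(Q)$.

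For a suitable $s$, its subcomplex $A_s$ is the subcomplex in Lemma \ref{lem:hom}, up to a change of grading that does not depend on the field. Take $(Y,\s)$ to be the corresponding large surgery from Theorem \ref{thm:large}. Then $d_\F(Y,\s)+2m_\F(P,Q)$ is independent of $\F$.
\end{proof}

\section{Passing to integer homology spheres}\label{sec:integral}

The goal of this section is the following result.

\begin{theorem}\label{thm:transfer}
For every spin$^c$ rational homology sphere $(Y,\s)$, there is an integer homology sphere $\Sigma$ such that $d_\F(\Sigma)-d_\F(Y,\s)$ is independent of $\F$.
\end{theorem}

We first show that \eqref{eq:ineq} can be made sharp by tying local knots in the attaching circles of a cobordism. We then choose an intersection form for which only $\s$ can achieve equality.

\subsection{Sharp cobordisms}

\begin{proposition}\label{prop:sharp}
Let $L$ be an $n$-component framed link in a rational homology sphere $Y$, with negative definite rational linking matrix. After tying suitable local knots in the components of $L$, the trace $W$, from $Y$ to $Y'$, satisfies
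\begin{equation}\label{eq:sharp}
d_\F(Y',\s')=\max_{\t|_{Y'}=\s'}\left(d_\F(Y,\t|_Y)+\frac{c_1(\t)^2+n}{4}\right)
\end{equation}
for every field $\F$ and every $\s'$.
\end{proposition}

\begin{proof}
Attach the handles one at a time. Each intermediate $3$-manifold is a rational homology sphere, in which the next component has negative self-linking number. Spin$^c$ structures glue uniquely along these manifolds, and $c_1^2$ is additive. So it suffices to treat a knot $K$.

Replace $K$ by $K\conn T_{2,2k+1}$. This does not change the homology of $W$, its intersection form, or its set of spin$^c$ structures. Let $\gamma$ be the right side of \eqref{eq:sharp}. It does not depend on $k$, and by Lemma \ref{lem:finite} it is bounded below independently of $\F$ and $\s'$. By \eqref{eq:ineq}, we need only show that $d_\F(Y',\s')\le\gamma$.

The complex of $K\conn T_{2,2k+1}$ is spanned by elements $U^m\,\mathbf g\otimes\sigma$. Here $\mathbf g$ is one of finitely many generators for $K$, at filtration level $(0,A(\mathbf g))$. The cell $\sigma$ has dimension at most $1$ and weight $(a,b)$, with $a\ge0$ and $a+b\ge k$. If this element lies in $A_s$, then $m\ge a$ and $m\ge b+A(\mathbf g)-s$. Hence $m\ge0$ and $2m\ge k+A(\mathbf g)-s$. It follows that the summand $A_\t$ in Theorem \ref{thm:cone} is supported in degrees at most
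\[
M+\delta(\t)-\max(0,\,k-s),
\]
where $M$ depends only on $(Y,K)$.

The function $\delta(\t)$ is quadratic in $s$, with negative leading coefficient, and it does not depend on $k$. Considering the cases $s\le k/2$ and $s>k/2$ separately, we see that the bound tends to $-\infty$ as $k\to\infty$, uniformly in $\t$. Choose $k$ so large that every $A_\t$ is supported in degrees less than $\gamma$, for all $\F$ and $\s'$.

A cycle in the mapping cone of degree greater than $\gamma$ is then a sum of cycles in the complexes $B_\t$. Each of these has degree greater than $d(B_\t)$, and so it is torsion.
\end{proof}

\begin{lemma}\label{lem:spin}
It suffices to prove Theorem \ref{thm:transfer} when $\s$ is induced by a spin structure.
\end{lemma}

\begin{proof}
Attach a $2$-handle along a knot $K$ Poincar\'e dual to $c_1(\s)$, with very negative framing and with a local knot as in Proposition \ref{prop:sharp}. Let $F$ be the core, extended down to $Y$ and oriented so that $\PD[F]$ restricts to $c_1(\s)$. Let $F^*$ be the cocore. Any extension $\t$ of $\s$ has
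\[
c_1(\t)=\PD[F]+m\PD[F^*]
\]
for some integer $m$.

Since $w_2(Y)=0$, the knot $K$ is null-homologous mod $2$. So there is a class $S\in H_2(W;\Z/2)$ that maps to $[F]\in H_2(W,Y;\Z/2)$. It satisfies $S\cdot S=S\cdot F$ and $S\cdot F^*=1$. As $c_1(\t)$ is characteristic, $m$ is even, and we may choose $\t$ with $m=0$. Then $\s'=\t|_{Y'}$ has $c_1=0$, so it is induced by a spin structure.

The extensions of $\s'$ to $W$ are $\t+k\PD[F]$, and they have $c_1^2=(2k+1)^2\hat S^2$. By Lemma \ref{lem:finite}, once the framing is negative enough, the maximum in \eqref{eq:sharp} is attained at $k=0$ or $k=-1$ over every field. These two structures are conjugate, so
\[
d_\F(Y',\s')=d_\F(Y,\s)+\tfrac14(\hat S^2+1).\qedhere
\]
\end{proof}

\subsection{Lattices with distant cosets}

The \emph{discriminant form} of an even lattice $\Lambda$ is the quadratic form on $\Lambda^*/\Lambda$ given by $y\mapsto y^2\in\Q/2\Z$.

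\begin{lemma}\label{lem:lattice}
Let $q\colon G\to\Q/2\Z$ be a nondegenerate quadratic form on a finite abelian group, and let $M>0$. There is an even, negative definite lattice $\Lambda$ with discriminant form $q$ such that $y^2\le-M$ for all $y\in\Lambda^*\smallsetminus\Lambda$.
\end{lemma}

\begin{proof}
By \cite[Corollary 1.10.2]{Ni}, there are even, negative definite lattices $\Lambda_\pm$ with discriminant forms $\pm q$. Both satisfy the conclusion for some $M>0$, so it is enough to show that $M$ can be doubled.

The discriminant group of $\Lambda_+^4\oplus\Lambda_-^3$ is $G^7$. Consider its subgroup
\[
I=\{(a+b+c,\ a,\ b,\ c;\ a+b,\ a+c,\ b+c)\mid a,b,c\in G\}.
\]
It is isotropic, because every quadratic form satisfies
\[
q(a+b+c)+q(a)+q(b)+q(c)=q(a+b)+q(a+c)+q(b+c).
\]
(For $G=\Z/2$, this is the subgroup that underlies Steane's quantum code \cite{St}.) The diagonal copy of $G$ is orthogonal to $I$ and carries the form $4q-3q=q$. Counting elements shows that $I^\perp$ is the direct sum of $I$ and the diagonal.

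The preimage $\Lambda'_+$ of $I$ in the dual of $\Lambda_+^4\oplus\Lambda_-^3$ is therefore an even lattice with discriminant form $I^\perp/I\cong(G,q)$. Since $I$ surjects onto each of the seven coordinates, every nonzero element of $I^\perp$ has at least two nonzero coordinates. So every $y\in(\Lambda_+')^*\smallsetminus\Lambda_+'$ has $y^2\le-2M$. Interchanging $\Lambda_+$ and $\Lambda_-$ gives $\Lambda'_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
By Lemma \ref{lem:spin}, we may assume that $\s$ is induced by a spin structure. This spin structure determines a quadratic refinement $q\colon H_1(Y)\to\Q/2\Z$ of the linking form. Its value $q([K])$ is the self-linking number of $K$ with respect to any framing for which the spin structure extends over the $2$-handle.

Use Lemma \ref{lem:finite} to choose $M$ greater than $|d_\F(Y,\s_1)-d_\F(Y,\s_2)|$ for all $\F$, $\s_1$, and $\s_2$. Let $\Lambda$ be given by Lemma \ref{lem:lattice}. Choose a basis $y_1,\dots,y_n$ of $\Lambda^*$, and choose disjoint knots representing the images of the $y_a$ in $H_1(Y)$. After changing crossings and framings, we may assume that their rational linking matrix is $(y_a\cdot y_b)$. Tie in local knots as in Proposition \ref{prop:sharp}, and let $W$ be the trace, from $Y$ to $\Sigma$. The spin structure extends over $W$; let $\t_0$ be the induced spin$^c$ structure.

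The boundary map $H_2(W,Y)\to H_1(Y)$ is the projection $\Lambda^*\to\Lambda^*/\Lambda$. So $H_1(W)=0$, the intersection lattice of $W$ is $\Lambda$, and $H^2(W)=\Lambda^*$. The exact sequence of $(W,\partial W)$ now gives
\[
\Lambda^*/\Lambda\cong H_1(Y)\oplus H_1(\Sigma),
\]
so $\Sigma$ is an integer homology sphere.

The spin$^c$ structures on $W$ are $\t_0+y$ for $y\in\Lambda^*$, and they have $c_1^2=4y^2$. If $y\in\Lambda$, then $\t_0+y$ restricts to $\s$, and $y^2\le0$. Otherwise, $y^2\le-M$. Hence the maximum in \eqref{eq:sharp} is attained at $y=0$, and
\[
d_\F(\Sigma)=d_\F(Y,\s)+n/4
\]
for every field $\F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:transfer} to the manifold from Theorem \ref{thm:QHS}, and reverse the orientation of the result. We obtain a homology sphere with $d_p=d_0+2$ and with $d_q=d_0$ for $q\ne p$. By Theorem \ref{thm:plumb}, the boundary of the negative $E_8$ plumbing has $d=2$ over every field. Taking the connected sum with copies of this manifold or its reverse, we arrange that $d_0=0$.
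\end{proof}

\section{Applications to cobordisms and cross-sections}\label{sec:app}

In this section, we give some consequences of Theorem \ref{thm:main}. A rational homology sphere that is Seifert fibered over $S^2$ bounds, with one of its orientations, a negative definite plumbing with at most one bad vertex. By Theorem \ref{thm:plumb}, its correction terms do not depend on the field.

\begin{proof}[Proof of Corollary \ref{cor:theta}]
The condition on the sequence is necessary by Lemma \ref{lem:finite}. Every sequence that satisfies it is realized by a connected sum of copies of $\pm\Sigma_p$ and the Poincar\'e sphere. By \eqref{eq:ineq} and additivity, the maps $\frac12(d_p-d_0)$ are homomorphisms on $\Theta^3_\Z$. They vanish on $\Theta_{SF}$, and they take the classes $[\Sigma_p]$ to the standard basis of $\bigoplus_p\Z$.
\end{proof}

\begin{corollary}
For distinct primes $p$ and $q$, the homology sphere $\Sigma_p\conn-\Sigma_q$ bounds no smooth definite $4$-manifold of either sign.
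\end{corollary}

\begin{proof}
A negative definite unimodular lattice has a characteristic vector whose square is at least minus the rank \cite{El}. So by \eqref{eq:ineq}, a homology sphere that bounds a negative definite manifold has $d_\F\ge0$ for every $\F$. Our manifold has $d_q=-2$, and its reverse has $d_p=-2$.
\end{proof}

The first homology spheres with this property were found by Nozaki, Sato, and Taniguchi \cite{NST}, using instanton homology.

\begin{proposition}\label{prop:cross}
Let $X$ be a smooth, closed, oriented $4$-manifold with the homology of $S^1\times S^3$. Suppose $X$ has a cross-section $\Sigma$ that is an integer homology sphere with $d_p(\Sigma)\ne d_0(\Sigma)$ for some $p$. Then $X$ has no cross-section of the form $R\conn n(S^1\times S^2)$, where $R$ is a connected sum of rational homology spheres that are Seifert fibered over $S^2$. Moreover, $X$ has no metric of positive scalar curvature.
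\end{proposition}

\begin{proof}
Suppose there is such a cross-section. Lift it and $\Sigma$ disjointly to the infinite cyclic cover, and let $W$ be the cobordism between the lifts. The intersection form of $W$ vanishes by \cite[Proposition 4.2]{LR}.

Attach $3$-handles along the $n$ spheres. The result is a cobordism between $\Sigma$ and $R$ whose intersection form still vanishes. Its boundary components are rational homology spheres, so it has $b_2=0$. Applying \eqref{eq:ineq} in both directions gives $d_\F(\Sigma)=d_\F(R,\s)$ for a spin$^c$ structure $\s$ that does not depend on $\F$. The right side is independent of $\F$, which is a contradiction.

If $X$ had positive scalar curvature, then by Schoen and Yau \cite{SY}, a generator of $H_3(X)$ would be represented by a hypersurface whose components all admit positive scalar curvature. One of these components is nonseparating, so it is a cross-section. By geometrization, it is a connected sum of spherical space forms and copies of $S^1\times S^2$, which we have just excluded.
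\end{proof}

If $p$ is odd and $\Sigma=\Sigma_p$, then all four invariants $\tilde d(\pm X,\pm y)$ of \cite{LR} vanish, since each is $\pm d_2(\Sigma_p)$. The obstruction in Proposition \ref{prop:cross} is thus invisible to them.

\begin{remark}
The knots in Section \ref{sec:seifert} lie in rational homology spheres, and the local knots in Section \ref{sec:integral} are very large. Our argument does not decide whether $\tau$ or $V_0$ of a knot in $S^3$ can depend on the field. Nor does it decide whether a manifold can be an L-space over one field but not over another.
\end{remark}

\end{document}
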